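# Branched coverings and torsion for the Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the profinite Grothendieck–Teichmüller group $\widehat{GT}$ is exactly the automorphism group of the tower formed by the profinite mapping class groups of all genera and the lifting maps of all finite branched coverings. It follows that the Nakamura–Schneps subgroup $\mathrm{I\!\Gamma}$ is all of $\widehat{GT}$, and that the Galois representations of newforms of weight at least 2 extend to $\widehat{GT}$. We also prove the Artin–Schreier theorem for $\widehat{GT}$: every nontrivial element of finite order is conjugate to complex conjugation.

## 1. Results

Groups are profinite completions unless called discrete, and subgroups are closed. Topological constructions are made on the discrete groups and extended by continuity. We write $\mathbf F_N$, $P_N$, $B_N$ for the free, pure braid and braid groups, $\sigma_i$ for the Artin generators, and $\Delta\in B_N$ for the half twist. In $B_4/\langle\Delta^2\rangle$ put $x_{i,i+1}=\sigma_i^2$ for $i\le3$, $x_{45}=(\sigma_1\sigma_2)^3$ and $x_{51}=(\sigma_2\sigma_3)^3$.

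The group $\widehat{GT}$ consists of the pairs $F=(\lambda,f)\in\widehat{\mathbb Z}^\times\times[\mathbf F_2,\mathbf F_2]$ such that $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ is an automorphism of $\mathbf F_2$ and

- (I) $f(x,y)f(y,x)=1$;
- (II) $f(x,y)x^mf(z,x)z^mf(y,z)y^m=1$, where $xyz=1$ and $m=(\lambda-1)/2$;
- (III) $f(x_{12},x_{23})f(x_{34},x_{45})f(x_{51},x_{12})f(x_{23},x_{34})f(x_{45},x_{51})=1$.

It contains $G_{\mathbb Q}=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ [Dr, I], and complex conjugation is $c=(-1,1)$. Whether $\widehat{GT}=G_{\mathbb Q}$ is open, and we do not settle it. We settle two natural tests for separating the groups: further geometric relations coming from coverings, and torsion.

### The Hurwitz–Teichmüller tower

A *surface* $S$ is a closed connected oriented surface of genus $g$ with $n$ points removed, $2g-2+n>0$, together with a base point. Homeomorphisms preserve the orientation and the base point, and may permute the punctures. Let $\pi_S$ be the fundamental group and $\Gamma_S$ the mapping class group. Point pushing makes $\pi_S$ a normal subgroup of $\Gamma_S$, and the quotient is the usual group $\widehat\Gamma_{g,[n]}$.

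The *cusps* of an open subgroup $U\subset\pi_S$ are the $U$-conjugacy classes of the groups $I\cap U$, where $I$ is an inertia subgroup at a puncture. A *covering datum* $\phi=(U,Q)$ consists of $U$ and a set $Q$ of its cusps. Let $S_\phi$ be the corresponding pointed cover with the cusps outside $Q$ filled in. We require it to be hyperbolic. If $L_\phi\subset\Gamma_S$ is the stabilizer of $\phi$, lifting homeomorphisms gives
$$\Gamma_S\supset L_\phi\xrightarrow{\ s_\phi\ }\Gamma_{S_\phi}.$$
These are the maps on fundamental groups from a Hurwitz stack to the moduli of its target and source curves. Forgetful maps, dessins d'enfants, origami curves and isogenies are special cases.

An *automorphism of the tower* is a family $\alpha_S\in\mathrm{Out}(\Gamma_S)$, one for each $(g,n)$, such that every representative $\theta$ of $\alpha_S$ has the following two properties.

1. It preserves $\pi_S$ and permutes its inertia subgroups. It therefore permutes covering data, and $S_{\theta\phi}\cong S_\phi$ by Riemann–Hurwitz.
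2. For every $\phi$ there is an isomorphism $\theta':\Gamma_{S_\phi}\to\Gamma_{S_{\theta\phi}}$ representing $\alpha_{S_\phi}$ with $\theta's_\phi=s_{\theta\phi}\theta$ on $L_\phi$.

**Theorem A.** *Drinfeld's action in genus zero extends uniquely to an action of $\widehat{GT}$ on this tower. It identifies $\widehat{GT}$ with the full automorphism group of the tower.*

By [LS1] there is a unique $g\in\mathbf F_2$ with $f(x,y)=g(y,x)^{-1}g(x,y)$. Modulo commutators, $g\equiv(xy)^{\rho_2}$ for some $\rho_2=\rho_2(F)$. Nakamura and Schneps [NS], following [LNS1], define $\mathrm{I\!\Gamma}\subset\widehat{GT}$ by two more relations:

- (III′) $f(\sigma_1\sigma_3,\sigma_2^2)=g(x_{45},x_{51})f(x_{12},x_{23})f(x_{34},x_{45})$ in $B_4/\langle\Delta^2\rangle\subset\widehat\Gamma_{0,[5]}$;
- (IV) $f(\sigma_1,\sigma_2^4)=\sigma_2^{8\rho_2}f(\sigma_1^2,\sigma_2^2)\sigma_1^{4\rho_2}(\sigma_1\sigma_2)^{-6\rho_2}$ in $B_3$.

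**Theorem B.** $\mathrm{I\!\Gamma}=\widehat{GT}$.

So the "Lego" action of [NS] on all mapping class groups, and the action on the surface modular operad in [BR], are actions of all of $\widehat{GT}$. This answers the questions on $\mathrm{I\!\Gamma}$ and the Lego action in [LNS2, §§1, 8].

**Theorem C.** *Every nontrivial finite subgroup of $\widehat{GT}$ is conjugate in $\widehat{GT}$ to $\{1,c\}$.*

**Theorem D.** *The $\ell$-adic Galois representation of every newform of weight at least 2 extends to a continuous representation $\widehat{GT}\to GL_2(\overline{\mathbb Q}_\ell)$.*

### Previous work

In genus zero, $\widehat{GT}$ was identified as an automorphism group in [HS, HMM, MN]. In higher genus, [HLS, NS] constructed actions of subgroups defined by extra relations. Lochak, Nakamura and Schneps [LNS2] showed that all of $\widehat{GT}$ acts on $\widehat\Gamma_{g,0}$ and $\widehat\Gamma_{g,1}$.

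The strongest earlier result is in Boggi's preprint [Bo]. It constructs a faithful action on the tower of all profinite mapping class groups and subsurface inclusions, and identifies $\widehat{GT}$ with the automorphism group of the procongruence version of that tower.

For coverings, Enriquez [E] treated the maps $z\mapsto z^n$, Tsujimura [T] treated genus zero Belyi maps, and [Bo] uses hyperelliptic covers. For torsion, Lochak and Schneps [LS1] showed that $c$ is self-centralizing. See [LS2] for the programme of comparing $\widehat{GT}$ with $G_{\mathbb Q}$.

The existence of an outer action in each genus is thus known, although we construct it afresh. What is new in Theorem A is the compatibility with arbitrary coverings and the determination of the automorphism group, for the full profinite completions and without the congruence subgroup property. To my knowledge Theorems B, C and D are also new.

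Describing mapping classes by liftable braids is a classical idea (see [BW]). The use of Scheiderer's cohomological results in this subject comes from [LS1]. The proof of Theorem C is independent of §§3–5.

## 2. Braids

We use Drinfeld's description of $\widehat{GT}$ [Dr, §4; Fr]. The profinite groupoids of parenthesized braids are generated, under composition and cabling, by the crossing $\tau$ and the associator $\alpha$. For $\lambda\in1+2\widehat{\mathbb Z}$, relations (I)–(III) say that $\tau^\lambda$ and $\alpha f(\sigma_1^2,\sigma_2^2)$ satisfy the pentagon axiom and the two hexagon axioms. They then define an endomorphism $F$ of these groupoids. It fixes objects and underlying permutations, and commutes with cabling and with deletion of strands.

At the left-normed object $((12)3)\cdots$ the action is
$$\sigma_1\mapsto\sigma_1^\lambda,\qquad \sigma_i\mapsto f(\sigma_i^2,y_i)\,\sigma_i^\lambda\, f(y_i,\sigma_i^2),\qquad y_i=\sigma_{i-1}\cdots\sigma_1^2\cdots\sigma_{i-1}.\tag{1}$$
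It raises $y_i$ and $\Delta^2$ to the power $\lambda$.

Add a last strand $*$. The kernel of its deletion is $\mathbf F_N=\langle x_1,\dots,x_N\rangle$, the fundamental group of the $N$-punctured disc, with boundary loop $\partial=x_1\cdots x_N$. For a parenthesization $v$ of $N$ letters, let $F_v$ be the action of $F\in\widehat{GT}$ on $\mathbf F_N\rtimes B_N$ at the object $(v)*$. It preserves both factors and sends $\partial$ to $\partial^\lambda$. The set
$$\mathcal A_N(F)=\{\mathrm{inn}(b)\circ F_v: b\in B_N\}$$
does not depend on $v$ and is multiplicative in $F$. We write $F_N$ for $F_v$ when $v$ is left-normed.

Let $m_1,\dots,m_N\ge0$ have sum $M$, and let $B'\subset B_N$ be the subgroup preserving the function $i\mapsto m_i$. Replacing strand $i$ by a block of $m_i$ parallel strands gives
$$\kappa:\mathbf F_N\rtimes B'\to\mathbf F_M\rtimes B_M.$$
The $i$-th block has its own braid group $B_{m_i}$ and free group $H_i=\mathbf F_{m_i}\subset\mathbf F_M$. Let $F'\in\mathcal A_M(F)$ correspond to the parenthesization that is left-normed within each block and left-normed among the blocks.

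**Lemma 1.** *We have $F'\kappa=\kappa F_N$, and $F'$ induces $F_{m_i}$ on $B_{m_i}$. There are $u_i\in\mathbf F_N$ with*
$$F_N(x_i)=u_ix_i^\lambda u_i^{-1},\qquad F'(h)=\kappa(u_i)F_{m_i}(h)\kappa(u_i)^{-1}\quad(h\in H_i).$$

*Proof.* The first sentence is compatibility with cabling. Let $\beta$ be the parenthesized braid that moves $*$ past the strands $N,\dots,i+1$ and brackets it with $i$. Then $x_i=\beta^{-1}\tau^2\beta$. Likewise $H_i$ is the conjugate by $\kappa(\beta)$ of the free group attached to the bracket formed by block $i$ and $*$.

Both formulas follow with $u_i=F(\beta)^{-1}\beta$. Deleting $*$ turns $\beta$ into an identity, so $u_i\in\mathbf F_N$. ∎

We also use the following standard facts.

- The group $\pi_S$ is torsion-free and centre-free. Its inertia subgroups are self-normalizing, and distinct ones meet trivially.
- In the first homology of a punctured surface, every relation among the positive loops around the punctures is a multiple of their sum.
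- *Hurwitz transitivity* [K]: the braid group acts transitively on the $N$-tuples of transpositions of a finite set that have a given product and generate a transitive group.

## 3. Construction of the action

A *colouring* of length $N$ is a pair $\mathfrak c=(U,Q)$. Here $U\subset\mathbf F_N$ is open, and $Q$ is a set of cusps of $U$ over the $N$ punctures, that is, of cycles of the $x_i$ on $\Omega=\mathbf F_N/U$. We require that $\partial$ fix every point outside the $\partial$-orbit of the base coset $\omega$. Let $d$ be the length of this orbit and put $r=|\Omega|-d$.

Geometrically, $\mathfrak c$ is a branched cover $C\to\mathbb P^1$ with a distinguished pole $p$ of order $d$, a chosen sheet at $p$, and $r$ further simple poles. Let $S_{\mathfrak c}$ be $C$, based at $p$, with $Q$ and these $r$ poles removed. We assume it is hyperbolic. Let $B_{\mathfrak c}\subset B_N$ be the stabilizer of $\mathfrak c$. Taking the lift that fixes the chosen sheet gives
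$$\ell_{\mathfrak c}:B_{\mathfrak c}\to\Gamma_{S_{\mathfrak c}}.$$

Each $\theta\in\mathcal A_N(F)$ gives a colouring $\theta\mathfrak c$ and a bijection $gU\mapsto\theta(g)\theta(U)$ of sheets. Hence it gives a bijection from the punctures of $S_{\mathfrak c}$ to those of $S_{\theta\mathfrak c}$. By Lemma 1 it preserves cycle types, and so the *type* $(g,r,d)$, where $g$ is the genus of $C$.

Call $\mathfrak c$ *simple* if $Q=\varnothing$ and each $x_i$ acts as a transposition. Call it *large* if also $d\ge2g+2$. By Hurwitz transitivity, $B_N$ is transitive on the simple colourings of a given type, even with the $r$ poles numbered.

**Lemma 2.** *If $\mathfrak c$ is large, then $\ell_{\mathfrak c}$ is surjective, and $\theta(\ker\ell_{\mathfrak c})=\ker\ell_{\theta\mathfrak c}$ for every $\theta\in\mathcal A_N(F)$.*

*Proof.* We first work with discrete groups. Let $\mathcal M$ be the moduli space of $(C,p,\{q_1,\dots,q_r\})$ with a nonzero tangent vector at each marked point. It is a connected complex manifold of dimension $3g-1+2r$. Its fundamental group is an extension of $\Gamma_{S_{\mathfrak c}}$ by the group generated by the boundary twists $T_p$ and $T_{q_j}$.

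Let $\mathcal V\to\mathcal M$ parametrize the meromorphic functions with leading term $z^{-d}$ at $p$, leading term $z^{-1}$ at each $q_j$, and no other poles. Here $z$ is a local coordinate normalized by the tangent vector. Since $H^1(C,\mathcal O((d-1)p))=0$, this is an affine bundle of rank $d-g$. Therefore
$$\pi_1\mathcal V=\pi_1\mathcal M,\qquad \dim\mathcal V=2g-1+2r+d=N.$$

By Riemann's existence theorem, the critical value map $\mathcal V\to\mathrm{Sym}^N\mathbb C$ has finite fibres. Over the configuration space it restricts to a covering $\mathcal V^\circ$ with fundamental group $B_{\mathfrak c}$. The map $\pi_1\mathcal V^\circ\to\pi_1\mathcal V$ is onto, so $\ell_{\mathfrak c}$ is onto.

The kernel of $\pi_1\mathcal V^\circ\to\pi_1\mathcal V$ is generated by meridians of the hypersurface $\mathcal V\setminus\mathcal V^\circ$. Because the fibres are finite, exactly two critical values collide at a general point of this hypersurface. The limit function is ramified over the collision point, so the monodromy around the colliding pair is nontrivial.

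We claim that $\ker\ell_{\mathfrak c}$ is generated by the following elements, where $b\in B_N$:

- (a) $b^{-1}\sigma_1^jb$, when this lies in $B_{\mathfrak c}$ and $x_1x_2$ acts nontrivially on the sheets of $b\mathfrak c$;
- (b) $b^{-1}\sigma_1b$, when $\langle x_1x_2,x_3,\dots,x_N\rangle$ fixes a sheet of $b\mathfrak c$;
- (c) $\Delta^{2d}$.

The meridians have the form (a). In case (a), the preimage of a disc around the first two punctures is a union of discs. The lift is the identity on their connected complement, so it is isotopically trivial.

In case (b), transitivity forces $x_1$ and $x_2$ to act as the same transposition, and this transposition moves the fixed sheet. That sheet belongs to a simple pole $q_j$, and the lift is $T_{q_j}$. Every $q_j$ occurs in this way, by Hurwitz transitivity. Finally, (c) lifts to $T_p\prod T_{q_j}^d$. This proves the claim.

The profinite kernel is the closure of the discrete one. It is therefore generated by the same list, with $b$ and $j$ profinite. Inner automorphisms carry the list for $\mathfrak c$ to the list for its image. The automorphism $F_N$ raises $\sigma_1$ and $\Delta^2$ to the power $\lambda$. By Lemma 1 for $(m_i)=(2,1,\dots,1)$, it preserves the subgroup in (b) and the conjugacy class of $\langle x_1x_2\rangle$. So $\theta(\ker\ell_{\mathfrak c})\subset\ker\ell_{\theta\mathfrak c}$, and the same argument applies to $\theta^{-1}$. ∎

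For large $\mathfrak c$ we thus obtain $\bar\theta:\Gamma_{S_{\mathfrak c}}\to\Gamma_{S_{\theta\mathfrak c}}$, together with a bijection of punctures. Such a pair, composed with homeomorphisms on both sides, will be called an *$F$-isomorphism* $S\to S'$. Call a pair *geometric* if it is induced by a homeomorphism followed by an element of $\Gamma_{S'}$.

For any colouring, $\theta=\mathrm{inn}(b)$ induces a geometric pair: write $b=b_0b_1$ with $b_0$ discrete and $b_1\in B_{\mathfrak c}$. Together with Hurwitz transitivity, this shows that for fixed $d$ the $F$-isomorphisms $S\to S'$ form a single $\Gamma_{S'}$-orbit. They are multiplicative in $F$.

**Proposition 3.** *The notion of $F$-isomorphism does not depend on $d$. For every colouring $\mathfrak c$ and every $\theta\in\mathcal A_N(F)$ there is an $F$-isomorphism $\bar\theta:S_{\mathfrak c}\to S_{\theta\mathfrak c}$ that agrees with $\theta$ on punctures and satisfies $\bar\theta\,\ell_{\mathfrak c}=\ell_{\theta\mathfrak c}\,\theta$.*

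*Proof.* Inner automorphisms are geometric, so we may take $\theta=F_N$.

*Simple colourings.* Let $\mathfrak c$ be simple of type $(g,r,d)$. A *stabilization* of $\mathfrak c$ is a simple colouring $\mathfrak c^+$ of length $N+1$ and type $(g,r,d+1)$ with $U^+\cap\mathbf F_N=U$. It has one new sheet, which $x_{N+1}$ joins to the $\partial$-orbit of $\omega$.

Both $S_{\mathfrak c}$ and $S_{\mathfrak c^+}$ are obtained from the original cover of the disc by attaching one pointed disc and $r$ once-punctured discs. We may therefore identify them. Then $B_{\mathfrak c}\subset B_{\mathfrak c^+}$, and $\ell_{\mathfrak c^+}$ extends $\ell_{\mathfrak c}$.

Apply Lemma 1 to two blocks of sizes $N$ and $1$. In $F'\mathfrak c^+$, the sheet $\omega'=\kappa(u_1)^{-1}F'(\omega)$ has stabilizer $F_N(U)$ in $\mathbf F_N$. The group $\kappa(\mathbf F_2)$ is $F'$-stable and fixes the sheets of the $r$ simple poles. So $\omega'$ belongs to the distinguished pole, and the embedding of sheets $F_N(y)\mapsto\kappa(u_1)^{-1}F'(y)$ matches the two bijections of punctures.

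The full twist of $B_{N+1}$ is central and rotates the chosen sheet around the distinguished pole. Composing $F'$ with conjugation by a suitable power of it gives $\theta^+\in\mathcal A_{N+1}(F)$ such that $\theta^+\mathfrak c^+$ is a stabilization of $F_N\mathfrak c$. Moreover $\theta^+$ agrees with $F_N$ on $B_N$ and on punctures.

For large $\mathfrak c$ this proves independence of $d$. Repeated stabilization then proves the proposition for all simple colourings.

*General colourings.* Put
$$m_i=|\Omega|-\#\{\text{cycles of }x_i\}+2\,\#\{\text{cycles of }x_i\text{ in }Q\}.$$
A *resolution* of $\mathfrak c$ is a simple colouring $\mathfrak d$ of length $M=\sum m_i$ with two properties.

- As a pointed $\mathbf F_N$-set via $\kappa$, its set of sheets is $\Omega$ together with one fixed point $\nu_z$ for each $z\in Q$.
- The orbits of $H_i$ are the cycles of $x_i$ not in $Q$, the sets $z\cup\{\nu_z\}$ for the cycles $z\in Q$ of $x_i$, and the remaining points $\nu_z$.

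Resolutions exist. Write each $e$-cycle as a product of $e-1$ transpositions, and for $z\in Q$ append $(j\,\nu_z)(j\,\nu_z)$ with $j\in z$. By Riemann–Hurwitz these numbers of transpositions are minimal on each orbit. So in every resolution the components over a small disc around block $i$ are discs, apart from one annulus for each cycle of $x_i$ in $Q$.

Transpositions in different orbits commute. Hurwitz transitivity therefore shows that $\prod B_{m_i}$ is transitive on the resolutions of $\mathfrak c$.

Let $G=(\prod B_{m_i})\rtimes B'$, with its maps to $B_M$ and $\mathrm{pr}:G\to B'$. Let $G_{\mathfrak d}$ be the stabilizer of $\mathfrak d$. A resolution determines $\mathfrak c$, and $\kappa(b)\mathfrak d$ resolves $b\mathfrak c$. By the transitivity just proved, $\mathrm{pr}(G_{\mathfrak d})=B_{\mathfrak c}$.

Let $Y\subset S_{\mathfrak c}$ be the part lying outside the preimages of the small discs. Both $S_{\mathfrak c}$ and $S_{\mathfrak d}$ are obtained from $Y$ by attaching a disc for each cycle not in $Q$ and a once-punctured disc for each $z\in Q$. In $S_{\mathfrak d}$ the latter is the annulus together with the sheet $\nu_z$. Identify the two surfaces accordingly. The Alexander trick gives $\ell_{\mathfrak d}=\ell_{\mathfrak c}\circ\mathrm{pr}$ on $G_{\mathfrak d}$.

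By Lemma 1, the $H_i$-orbits in $F'\mathfrak d$ are the sets $\kappa(u_i)^{-1}F'(O)$, where $O$ is an $H_i$-orbit in $\mathfrak d$. Also $F_N$ sends the cusp $z$ to the cycle $u_i^{-1}F_N(z)$. So $F'\mathfrak d$ resolves $F_N\mathfrak c$, compatibly with punctures.

Finally, $F'$ is compatible with the automorphism $((F_{m_i}),F_N)$ of $G$, which induces $F_N$ on $B'$. Hence the $F$-isomorphism for $(\mathfrak d,F')$ also works for $(\mathfrak c,F_N)$. ∎

## 4. Proof of Theorem A

Let $\alpha_S(F)$ be the outer class of the $F$-isomorphisms $S\to S$. The one-sheeted colouring with all cusps in $Q$ gives $B_N\to B_N/\langle\Delta^2\rangle=\Gamma_S$, where $S$ is the $N$-punctured sphere based at $\infty$. By Proposition 3, $\alpha_S$ is therefore Drinfeld's action in genus zero.

**Step 1: surjective models.** *Every $S$ is $S_{\mathfrak c}$ for a colouring with $r=0$ and $\ell_{\mathfrak c}$ onto. It is also $S_\psi$ for a datum $\psi$ on a sphere with at least four punctures, with $s_\psi$ onto.*

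Consider the moduli space of $(C,p,\{y_1,\dots,y_n\})$ with a tangent vector at $p$. Over it take the affine bundle of functions with a normalized pole of large order at $p$ and no other pole. The condition that the critical values and the values at the $y_j$ be all distinct defines a nonempty Zariski open set. This set is a covering of a configuration space, and its fundamental group maps onto that of the moduli space. This gives $\mathfrak c$.

To get $\psi$, do the same with one more point $y_0$, and keep only the braids whose lifts fix $y_0$. Use $y_0$ and its image as base points, regard $\infty$ as a puncture of the sphere, and fill in $p$.

**Step 2: filling punctures.** Take $\mathfrak c=(U,Q)$ as in Step 1. For $Q'\subset Q$ let $\mathfrak c'=(U,Q')$. Then $B_{\mathfrak c}\cap B_{\mathfrak c'}$ maps onto the stabilizer of $Q'$ in $\Gamma_S$. Proposition 3, applied to $\mathfrak c$ and $\mathfrak c'$, shows that an $F$-isomorphism induces an $F$-isomorphism when corresponding punctures are filled in.

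**Step 3: covers of spheres.** Let $S$ be the $N$-punctured sphere based at $\infty$, and let $\theta\in\mathcal A_N(F)$. The point-pushing subgroup of $\Gamma_S$ is normally generated by the braid $y_N$ of (1), so $\theta$ preserves it.

The automorphism $\theta$ also acts on $\pi_S=\mathbf F_N/\langle\!\langle\partial\rangle\!\rangle$, compatibly with the action of $\Gamma_S$. Since $\pi_S$ is centre-free, these two actions of $\theta$ on $\pi_S$ coincide. Property 1 now follows from Lemma 1.

A datum $\phi$ on $S$ is a colouring $\mathfrak c$ with $d=1$. We have $L_\phi=B_{\mathfrak c}/\langle\Delta^2\rangle$, and $S_\phi$ is $S_{\mathfrak c}$ with the $r$ simple poles filled in. Proposition 3 and Step 2 give property 2.

**Step 4: arbitrary base.** Write $S=S_\psi$ as in Step 1, where $\psi=(U,Q)$ is a datum on a sphere $S_0$. Let $\theta$ represent $\alpha_{S_0}(F)$, and let $\theta'$ be the $F$-isomorphism with $\theta's_\psi=s_{\theta\psi}\theta$. It suffices to check both properties for $\theta'$. Property 1 holds because $s_\psi$ restricts to the natural surjection $U\to\pi_S$.

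A datum $\phi$ on $S$ pulls back to a datum $\chi$ on $S_0$ with $S_\chi=S_\phi$. We have $s_\chi=s_\phi s_\psi$ on $s_\psi^{-1}(L_\phi)$, and $\theta\chi$ is the pullback of $\theta'\phi$. Step 3 gives an $F$-isomorphism $\theta''$ with
$$\theta''s_\phi s_\psi=s_{\theta\chi}\theta=s_{\theta'\phi}\,\theta's_\psi .$$
Since $s_\psi$ is onto, property 2 follows.

**Step 5: there are no other automorphisms.** Minamide and Nakamura proved that $\widehat{GT}\to\mathrm{Out}(B_N/\langle\Delta^2\rangle)$ is bijective for $N\ge4$ [MN, Theorem B]. So on the $N$-punctured sphere, a tower automorphism comes from a unique element of $\widehat{GT}$.

Whenever $s_\phi$ is onto, property 2 shows that $\alpha_S$ determines $\alpha_{S_\phi}$. Applied to filling one puncture, this shows that the element is independent of $N$. Applied to the data $\psi$ of Step 1, it shows that this element determines the whole family. ∎

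The outer Galois actions form an automorphism of the tower, because Galois conjugation permutes the Hurwitz stacks together with their two maps. By Step 5, our action extends the Galois action.

## 5. Proof of Theorem B

Let $U\subset\mathbf F_2$ be the subgroup of index two containing $x^2$ and $y$. In $U^{\rm ab}$, written additively, the image of $[\mathbf F_2,\mathbf F_2]$ is generated by $[y]-[xyx^{-1}]$. Define $\rho\in\widehat{\mathbb Z}$ by
$$[f]=\rho\,([y]-[xyx^{-1}]).\tag{2}$$
We will see that $\rho=\rho_2$.

**Lemma 4.** *If $(ab)^2=1$ in a profinite group, then $f(a,b^2)=b^{4\rho}f(a^2,b)a^{4\rho}$.*

*Proof.* View $\mathbf F_2$ as the group of the thrice-punctured sphere, and fill in the cusp $(xy)^2$ of $U$. This gives another thrice-punctured sphere, whose group $T$ has standard basis $x^2,y$.

The automorphism of $T$ induced by $F$ is $x^2\mapsto x^{2\lambda}$, $y\mapsto f(x,y)^{-1}y^\lambda f(x,y)$. It fixes each cusp. By Theorem A it differs by an inner automorphism from the standard action of $F$ in the basis $x^2,y$. Inertia subgroups are self-centralizing, so
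$$f(x,y)=y^if(x^2,y)x^{2j}\quad\text{in }T$$
for some $i,j\in\widehat{\mathbb Z}$.

In $T^{\rm ab}$ we have $[xyx^{-1}]=-[x^2]-[y]$, so (2) gives $i=2\rho$ and $j=\rho$. Hence $f(a,b)=b^{2\rho}f(a^2,b)a^{2\rho}$. Exchanging $a$ and $b$ and using (I) gives $f(a,b^2)=b^{2\rho}f(a,b)a^{2\rho}$. Combine the two. ∎

Take $a=\sigma_1$ and $b=\sigma_2^2$ in $B_3/\langle\Delta^2\rangle$. Lemma 4 gives (IV) modulo the centre, with $\rho$ in place of $\rho_2$. The central factor is then determined by the abelianization of $B_3$.

For (III′) we work in $\Gamma=B_4/\langle\Delta^2\rangle$ with $a=\sigma_1\sigma_3$ and $b=\sigma_2$. Here $(ab)^2=\Delta$ commutes with $a$ and $b$.

**Lemma 5.** *The centralizer of $a$ in $\Gamma$ is $\langle\sigma_1,\sigma_3,\Delta\rangle$. The centralizer of $x_{23}$ in the pure subgroup is $\langle x_{23}\rangle\times\langle x_{45},x_{51}\rangle$, and $x_{45},x_{51}$ generate a free group of rank two.*

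*Proof.* For the second statement, delete strand 3. The kernel is free with $x_{23}$ as a basis element. The elements $x_{45},x_{51}$ commute with $x_{23}$ and map to a basis of the free quotient. The statement follows.

For the first, put $p=\sigma_1\sigma_3^{-1}$ and $q=\sigma_2p\sigma_2^{-1}$. These freely generate the kernel $K$ of the standard map $\Gamma\to\widehat{SL_2(\mathbb Z)}$. This map sends $a$ to $\sigma_1^2$ and $\Delta$ to $-1$, and the centralizer of $\sigma_1^2$ there is $\pm\langle\sigma_1\rangle$. So it suffices to show that every $u\in K$ commuting with $a$ lies in $\langle p\rangle$. The braid relations give $apa^{-1}=p$ and $aqa^{-1}=p^{-1}qp^{-1}$.

Suppose that $u\notin\langle p\rangle$ in some finite quotient of $K$, and let $k$ be the order of $p$ there. Consider the $\widehat{\mathbb Z}$-valued 1-chain traced by $u$ in the Cayley graph of this quotient. Let $A$ and $B$ be its total coefficients on the $q$-edges starting and ending, respectively, on the $p$-cycle through $1$. The boundary of the chain gives $A-B=1$.

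Conjugation by $a^k$ replaces $q$ by $p^{-k}qp^{-k}$, so it changes the coefficient of that cycle by $-(A+B)$. Hence $A+B=0$. Then $2A=1$ in $\widehat{\mathbb Z}$, which is impossible. ∎

Consider the colouring of length 3 given by $z\mapsto z^2$, with punctures $0,1,4$ and $Q=\{\pm1,\pm2\}$. It is fixed by $F_3$, and its lifting map sends $\sigma_1^2\mapsto b$ and $\sigma_2\mapsto a$. By Proposition 3, the outer class of $F$ on $\Gamma$ has a representative with
$$b\mapsto b^\lambda,\qquad a\mapsto f(a^2,b)\,a^\lambda f(a^2,b)^{-1}.$$
By Lemma 4 in $\langle a,b\rangle/\langle\Delta\rangle$, it therefore has a representative with
$$a\mapsto a^\lambda,\qquad b\mapsto R^{-1}b^\lambda R,\qquad R=f(a,b^2).$$
On the other hand, conjugating (1) by $f(x_{45},x_{34})$ gives a representative with
$$a\mapsto a^\lambda,\qquad b\mapsto P^{-1}b^\lambda P,\qquad P=f(x_{12},x_{23})f(x_{34},x_{45}).$$

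These last two representatives differ by conjugation by an element centralizing $a$. Since $\Delta$ centralizes $\langle a,b\rangle$, Lemma 5 gives $R=vP\sigma_1^i\sigma_3^j$ with $v$ commuting with $\sigma_2$. The elements $R$ and $P$ are pure, so $(12)^i(34)^j$ commutes with $(23)$. Hence $i$ and $j$ are even, and $v$ is pure. By Lemma 5 again,
$$R=x_{23}^{k}\,G(x_{45},x_{51})\,P\,x_{12}^{i/2}x_{34}^{j/2}$$
for some $k\in\widehat{\mathbb Z}$ and $G\in\mathbf F_2$.

The abelianization of the pure subgroup has basis $x_{12},x_{23},x_{34},x_{45},x_{51}$. By (2), the class of $R$ is
$$\rho([x_{23}]-[x_{14}])=\rho([x_{45}]+[x_{51}]).$$
So $i=j=k=0$ and $G\equiv(xy)^\rho$.

Conjugation by $\Delta$ fixes $R$ and $x_{23}$, and exchanges $x_{12}\leftrightarrow x_{34}$ and $x_{45}\leftrightarrow x_{51}$. Thus
$$G(x_{45},x_{51})f(x_{12},x_{23})f(x_{34},x_{45})=G(x_{51},x_{45})f(x_{34},x_{23})f(x_{12},x_{51}).$$
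By (I) and (III), this says $G(y,x)^{-1}G(x,y)=f(x,y)$. Therefore $G=g$ and $\rho=\rho_2$, which proves both (III′) and (IV). ∎

## 6. Proof of Theorem C

The real locus of a surface consists of circles and of arcs joining cusps. We first prove a profinite form of this fact.

**Lemma 6.** *Let $\pi$ be the fundamental group of a sphere with at least three punctures, and let $t$ be an automorphism of prime order $p$. Suppose that, for some $\lambda\in\widehat{\mathbb Z}^\times$, $t$ sends each positive inertia generator to the $\lambda$-th power of a positive inertia generator. Suppose also that $t$ normalizes an inertia subgroup $I_0$.*

*Then $p=2$ and $\lambda=-1$. Moreover $t$ normalizes exactly two inertia subgroups and fixes no nontrivial element of $\pi$.*

*Proof.* We have $\lambda^p=1$. So either the $p$-component $\lambda_p$ is $1$, or $p=2$ and $\lambda_2=-1$.

Let $V\subset\pi$ be a $t$-stable open normal subgroup with set of cusps $X$. Put $C=\langle t\rangle$ and $E=V\rtimes C$. For $e\in X$ choose an inertia group $I_e\subset V$ with positive generator $\iota_e$. If $e\in X^C$, its normalizer $D_e$ in $E$ is an extension of $C$ by $I_e$. Cohomology has coefficients $\mathbb F_p$ unless indicated, and $n$ denotes a large integer.

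We use Scheiderer's profinite Brown theorem [S]. It concerns a profinite group of finite virtual cohomological $p$-dimension with no subgroup $(\mathbb Z/p)^2$. In large degree, restriction to the product of the cohomology groups of the normalizers of the subgroups of order $p$, one from each conjugacy class, is injective with dense image. Since $H^n(E)$ is finite, we obtain
$$H^n(E)\xrightarrow{\ \sim\ }\bigoplus_s H^n(Z_V(s)\times\langle s\rangle),\tag{3}$$
where $s$ runs over the $V$-conjugacy classes of elements of order $p$ in $Vt$.

The Hochschild–Serre spectral sequences for $E\to C$ and $D_e\to C$ have two rows. They give compatible maps
$$H^n(E)\to H^{n-1}(C,H^1(V)),\qquad r_e:H^n(D_e)\to H^{n-1}(C),$$
where $H^1(I_e)$ is identified with $\mathbb F_p$ by evaluation at $\iota_e$. Evaluation at the $\iota_e$ is a $C$-map $H^1(V)\to\mathbb F_p[X]$ whose values have coordinate sum zero. Free orbits in $X$ contribute no higher cohomology. Therefore
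$$\sum_{e\in X^C}r_e(\xi|_{D_e})=0\qquad\text{for all }\xi\in H^n(E).\tag{4}$$

*The case $\lambda_p=1$ is impossible.* Let $X_t\subset X$ be the nonempty set of cusps represented by an inertia subgroup that $t$ normalizes. Let $\chi\in H^1(V)$, and let $u$ generate $H^2(C)$. By (3), some $\xi\in H^{2k+1}(E)$ restricts to $\chi\times u^k$ on $Z_V(t)\times C$ and to zero on the other factors.

A Sylow $p$-subgroup of $D_e$ is either isomorphic to $\mathbb Z_p$, or is the product of the $p$-part of $I_e$ with some $\langle s\rangle$. Hence, up to a common sign, $r_e(\xi)=\chi(\iota_e)u^k$ for $e\in X_t$, and $r_e(\xi)=0$ otherwise. By (4), $\sum_{e\in X_t}\iota_e=0$ in $H_1(V,\mathbb F_p)$. This forces $X_t=X$.

As $V$ was arbitrary, $t$ normalizes every inertia subgroup. Then so does $g^{-1}t(g)$ for each $g\in\pi$, which implies $t(g)=g$. This contradicts $t\ne1$.

*The case $p=2$, $\lambda_2=-1$.* Modulo the odd part of $I_e$, the group $D_e$ is the pro-2 infinite dihedral group. It has two classes of involutions, and restriction to them identifies $H^n(D_e)$ with $\mathbb F_2^2$. The map $r_e$ is onto and kills the image of $H^n(C)$, so it is the sum of the two coordinates.

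Call these classes of involutions *ends*. There are $2|X^C|$ of them. Call the conjugacy classes of involutions in $E$ *arcs*, so that each end belongs to one arc. By (3), the image of
$$H^n(E)\to\bigoplus_{e\in X^C}H^n(D_e)\tag{5}$$
consists of the functions on ends that are constant on arcs. Its rank $m$ is the number of arcs having an end. By (4), each arc has an even number of ends, so $m\le|X^C|$.

We prove the reverse inequality by duality. Let $\mathcal Q$ be the module of continuous $\mathbb F_2$-valued functions on the space of inertia subgroups, modulo constants. By Shapiro's lemma and the five lemma, $H^i(V,\mathcal Q)$ is the compactly supported cohomology $H_c^{i+1}$ of the covering surface. By Poincaré duality, the $C$-equivariant cup product
$$H^1(V)\times H^0(V,\mathcal Q)\to H^1(V,\mathcal Q)=\mathbb F_2$$
is perfect.

Let $h$ be the number of trivial summands of the $C$-module $H^1(V)$. Its dual has the same number. The spectral sequences give $\dim H^n(E,\mathcal Q)\le1+h$. They also give $\dim H^n(E)=1+h$, because $E\to C$ splits. The map (5) occurs in the long exact sequence for $\mathcal Q$, whence
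$$\dim H^n(E,\mathcal Q)=(2|X^C|-m)+(1+h-m).$$
Thus $m\ge|X^C|$. Every arc therefore has zero or two ends.

For $V=\pi$, the arc of $t$ has an end at $I_0$ and one other end. So $t$ normalizes a second inertia subgroup $I_1$. If it normalized three, they would give three ends on one arc for small $V$.

The fixed group of $t$ permutes $I_0$ and $I_1$, so a subgroup of index at most two lies in $I_0\cap I_1=1$. Since $\pi$ is torsion-free, the fixed group is trivial. In particular $t$ fixes no nontrivial element of $I_0$, so $\lambda=-1$. ∎

Now let $F=(\lambda,f)\in\widehat{GT}$ have prime order. We construct an element conjugating $c$ to $F$. Put $\pi=P_3/\langle\Delta^2\rangle$, with $x=\sigma_1^2$, $y=\sigma_2^2$ and $z=(xy)^{-1}=\sigma_1y\sigma_1^{-1}$. By Lemma 6, $F$ is an involution and $\lambda=-1$.

**Step 1: no fixed pure braids.** At the left-normed object, both $F$ and $F^\sharp=\mathrm{inn}(\sigma_1^{-1})\circ F$ are involutions. *Neither fixes a nontrivial element of $P_4$.*

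Indeed, $P_4$ has a stable filtration with quotients $\mathbf F_3$, the centre of $P_3$, and $\pi$. Both involutions invert that centre. Lemma 6 applies to $\pi$ with $I_0=\langle x\rangle$, and to the four-punctured sphere group $\mathbf F_3$ with $I_0=\langle\partial\rangle$.

**Step 2: a fixed associator.** For $w\in\{x,y,z\}$ we have $F(w)=k_ww^{-1}k_w^{-1}$, where
$$k_x=1,\qquad k_y=f^{-1},\qquad k_z=(\sigma_1^{-1}f^{-1}\sigma_1)x^{-1}.$$
Let $v\langle w\rangle v^{-1}$ be the second inertia subgroup normalized by $F$. Then $v^{-1}F(v)k_w=w^j$ for some $j$. In $\pi^{\rm ab}/2$ this shows that $w\ne z$ and that $j$ is even. Replacing $v$ by $vw^{j/2}$, we may take $j=0$.

If $w=x$, then $v$ is fixed and hence trivial, which is a contradiction. So $w=y$ and $F(v)=vf$. Put $h=v^{-1}$. Then $h=fF(h)$, and abelianizing shows $h\in[\pi,\pi]$. Hence
$$\alpha'=\alpha\,h(\sigma_1^2,\sigma_2^2)$$
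is fixed by $F$. The two sides of the pentagon axiom for $\alpha'$ differ by an $F$-fixed element of $P_4$. By Step 1, $\alpha'$ satisfies the pentagon.

**Step 3: a braiding.** The geometric model here is a pair of complex conjugate points passing around a real point. Let $Z$ denote a bracketed pair of strands and $\epsilon$ its half twist. On morphisms carrying this pair to itself, define the involution $F^\sharp(\beta)=\epsilon^{-1}F(\beta)\epsilon$.

We claim that there is an $F^\sharp$-fixed morphism $\gamma:Z\bullet\to\bullet Z$, where $\bullet$ is a single strand. Let $\gamma_0$ be the cabled crossing. Then $F^\sharp(\gamma_0)=\gamma_0\eta^{-1}$ with $\eta=\Delta^2x^{-1}\in P_3$. So $\gamma=\gamma_0w$ is fixed exactly when
$$F^\sharp(w)w^{-1}=\eta.\tag{6}$$

The involution $F^\sharp$ exchanges the cusps $y$ and $z$. The second inertia subgroup of $\pi$ that it normalizes is therefore $v\langle x\rangle v^{-1}$ with $v\notin\langle x\rangle$. Thus $v^{-1}F^\sharp(v)=x^j$. Here $j$ is odd, since otherwise $vx^{j/2}$ would be fixed. After multiplying $v$ on the right by a power of $x$, we have $j=1$. Then $w=v^{-1}$ solves (6) modulo the centre.

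Lift $w$ to $P_3$, so that $F^\sharp(w)w^{-1}=\eta\Delta^{2i}$. The linking number of the two strands of $Z$ is even on the left and equals $i$ on the right. So $i$ is even, and $w\Delta^{i}\in P_3$ solves (6). This proves the claim.

Now consider the hexagon
$$\alpha'_{\bullet,\bullet,Z}\circ\gamma_{Z,(\bullet\bullet)}\circ\alpha'_{Z,\bullet,\bullet}=(1\otimes\gamma)\circ\alpha'_{\bullet,Z,\bullet}\circ(\gamma\otimes1).$$
All six morphisms are fixed by $F^\sharp$, and the two sides have the same underlying permutation. So the equality holds by Step 1.

Delete one strand of $Z$. Then $\gamma$ becomes $\tau^\mu$ for some $\mu\in1+2\widehat{\mathbb Z}$, and we obtain the first hexagon axiom for $(\tau^\mu,\alpha')$. Applying $F$ gives the first hexagon axiom for $(\tau^{-\mu},\alpha')$, which is the second for $(\tau^\mu,\alpha')$.

Thus $H=(\mu,h)$ satisfies (I)–(III). Evaluating on $\tau$ and $\alpha$ shows that $F\circ H=H\circ c$.

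**Step 4: $H$ is invertible.** It induces an endomorphism of $B_3/\langle\Delta^2\rangle=\widehat{PSL_2(\mathbb Z)}$ sending each $\sigma_i$ to a conjugate of $\sigma_i^\mu$. The element $H(\Delta)$ has square $1$ and odd permutation. All involutions in this profinite free product of $\mathbb Z/2$ and $\mathbb Z/3$ are conjugate [HR], so $H(\Delta)$ is conjugate to $\Delta$.

If a prime $\ell$ divided $\mu$, the image of $H$ would be trivial in $PSL_2(\mathbb F_\ell)$, whereas $\Delta$ is not. Hence $\mu\in\widehat{\mathbb Z}^\times$.

So $H(x),H(y),H(z)$ generate inertia subgroups at the three punctures, and their product is $1$. If an open subgroup $V\subset\pi$ contains them, they give a homology relation among three unramified cusps of $V$. These must be all the cusps, so $V=\pi$. Therefore $H$ is onto on $\pi$, and hence bijective.

We conclude that $H\in\widehat{GT}$ and $F=HcH^{-1}$. In particular, no element of prime order lies in the kernel of $\lambda_2:\widehat{GT}\to\mathbb Z_2^\times$. Every finite subgroup thus embeds in the torsion subgroup $\{\pm1\}$ of $\mathbb Z_2^\times$. This proves Theorem C. ∎

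## 7. Proof of Theorem D

Let $S$ be a once-punctured torus. Then $\Gamma_S$ acts faithfully on $\pi_S$ [A], and in particular is centre-free. The pairs $(F,\theta)$, with $\theta$ an $F$-isomorphism $S\to S$, form an extension $\mathcal A$ of $\widehat{GT}$ by $\Gamma_S$.

The quotient $\mathcal E=\mathcal A/\pi_S$ is an extension of $\widehat{GT}$ by $\widehat{SL_2(\mathbb Z)}$, and it acts on $T=\pi_S^{\rm ab}$. Our action extends the Galois action. So the part of $\mathcal E$ over $G_{\mathbb Q}$ is $\pi_1(\mathcal M_{1,1/\mathbb Q})$, acting on the Tate module.

Let $\mathcal E_1$ be the stabilizer of a point of order $N$ in $T/NT$. It is an extension of $\widehat{GT}$ by $\widehat{\Gamma_1(N)}$. Thus $\widehat{GT}$ acts continuously on
$$W=H^1\bigl(\widehat{\Gamma_1(N)},\ \mathrm{Sym}^{k-2}\mathrm{Hom}(T,\mathbb Q_\ell)\bigr)\otimes\overline{\mathbb Q}_\ell,$$
extending the Galois action on the étale cohomology of the modular curve. The diamond operators commute with this action, since they are induced by elements of $\Gamma_0(N)$, which normalize $\mathcal E_1$ and have trivial image in $\widehat{GT}$.

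For a prime $p\nmid N$, let $\phi=(U,Q)$ with $U$ normal of index $p$ and $Q$ a single cusp. Then $S_\phi$ is a once-punctured torus whose homology is a submodule $T'\subset T$ of index $p$.

By Theorem A, each $(F,\theta)$ in the stabilizer $\mathcal A_\phi$ induces an $F$-isomorphism of $S_\phi$. It is unique, because its action on $\pi_{S_\phi}$ is prescribed. Since $\pi_S/U$ permutes the cusps of $U$ simply transitively, $\mathcal A_\phi/U$ is the stabilizer of $T'$ in $\mathcal E$.

Identify $S_\phi$ with $S$ compatibly with the chosen point of $T'/NT'=T/NT$. We obtain two homomorphisms over $\widehat{GT}$,
$$i,j:\mathrm{Stab}_{\mathcal E_1}(T')\to\mathcal E_1,$$
namely the inclusion and the lifting map. Their source surjects onto $\widehat{GT}$, and the inclusion $T'\subset T$ identifies the two pullbacks of the coefficient module.

On geometric fundamental groups, $i$ and $j$ are the two maps of the Hecke correspondence of degree $p$. Pullback and corestriction commute with conjugation, so $i_*j^*$ commutes with $\widehat{GT}$. Hence so does the Hecke operator $T_p$.

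For a newform of weight $k$ and level $N$, the simultaneous eigenspace of these operators in $W$ is two-dimensional, by Eichler–Shimura theory and multiplicity one. It is stable under $\widehat{GT}$. By Deligne's construction [De], $G_{\mathbb Q}$ acts on it by the representation of the newform, up to a dual and a twist by a character, depending on conventions. Characters of $G_{\mathbb Q}$ extend to $\widehat{GT}$ through $\lambda$, by the Kronecker–Weber theorem. This proves Theorem D. ∎
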